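# Almost all orbits of a discretised rotation are periodic

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is conjectured that, for every real $|\lambda|<2$, all orbits of the discretised rotation $(x,y)\mapsto(\lfloor\lambda x\rfloor-y,\,x)$ of $\mathbb Z^2$ are periodic. This is known for eleven values of $\lambda$. We prove a density-one form of the conjecture for every $\lambda$: among the orbits meeting a disc of radius $R$, the proportion that are periodic tends to $1$. When the rotation number is irrational, only $o(R)$ of these orbits escape, almost every point of the symmetry lines is periodic, and we obtain an asymptotic formula for the number of symmetric periodic orbits. The main step is to show that the round-off errors form a weakly mixing process for every irrational rotation number.

## 1. Introduction

Fix $\lambda=2\cos\theta$ with $0<\theta<\pi$, and fix $\eta\in[0,1)$. Put
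$$f(x)=\lfloor\lambda x+\eta\rfloor,\qquad F(x,y)=(f(x)-y,\;x).$$
The choice $\eta=0$ is rounding down, and $\eta=1/2$ is rounding to the nearest integer. Without rounding, the map is conjugate to the rotation by $\theta$ and preserves the norm
$$\|(x,y)\|=\frac{\sqrt{x^2-\lambda xy+y^2}}{\sin\theta}.$$
Since $F$ is a bijection of $\mathbb Z^2$, every orbit is either periodic or *escapes*, meaning that it tends to infinity in both directions of time.

The central conjecture of the subject says that, for $\eta=0$ and every $\lambda$, no orbit escapes. Equivalently, every integer sequence with $0\le a_{n+1}-\lambda a_n+a_{n-1}<1$ is periodic. The conjecture arose in the study of Hamiltonian round-off [Vi] and of shift radix systems [ABPT, KT]. It is Conjecture 1 of Reeve-Black's thesis [RB].

### Previous results

* The conjecture is trivial for $\lambda=0,\pm1$. It is otherwise known only for $\lambda=(\pm1\pm\sqrt5)/2,\ \pm\sqrt2,\ \pm\sqrt3$. These cases were completed by Akiyama, Brunotte, Pethő and Steiner [ABPS], following [LHV, KLV].
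* For general $\lambda$, the best result I know is due to Akiyama and Pethő [AP]. They found at least $cR$ periodic orbits within radius $R$, by comparing the number of symmetric points with an $O(R)$ bound for the number of escaping orbits. This leaves open that a positive proportion of all orbits escape.
* Reeve-Black and Vivaldi [RV, RB] found a positive density of periodic points in certain regions at distance $O(1/\lambda)$ from the origin, in the limit $\lambda\to0$.

### New results

Let $B_R=\{z\in\mathbb Z^2:\|z\|\le R\}$. Let $\mathrm{Per}(R)$ and $\mathrm{Esc}(R)$ be the numbers of periodic and escaping orbits that meet $B_R$. Implied constants may depend on $\lambda$ and $\eta$.

**Theorem 1.** *For every $\lambda\in(-2,2)$ and $\eta\in[0,1)$,*
$$\lim_{R\to\infty}\frac{\mathrm{Per}(R)}{\mathrm{Per}(R)+\mathrm{Esc}(R)}=1 .$$

Call a lattice point $(x,y)$ *symmetric* if $x=y$ or $2x=f(y)$. These are the fixed points of the two standard reversing involutions of $F$. An orbit is *symmetric* if it contains a symmetric point. We have $\|(x,x)\|=|x|/\cos(\theta/2)$ and $\|(f(y)/2,y)\|=|y|+O(1)$. Hence $B_R$ contains $\kappa R+o(R)$ symmetric points, where
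$$\kappa=2\cos(\theta/2)+2d$$
and $d$ is the density of the integers $y$ with $f(y)$ even. For irrational $\lambda$ we have $d=1/2$.

**Theorem 2.** *Suppose that $\theta/\pi$ is irrational.*

*(a) $\mathrm{Esc}(R)=o(R)$. If $\lambda$ is rational, then $\mathrm{Esc}(R)=O(R/\sqrt{\log R})$.*

*(b) Let $\tau>0$. For all but $o(R)$ of the symmetric points $z\in B_R$, the orbit of $z$ is periodic and satisfies $(1-\tau)\|z\|\le\|F^nz\|\le(1+\tau)\|z\|$ for all $n$.*

*(c) The number of symmetric periodic orbits meeting $B_R$ is $\tfrac12\kappa R+o(R)$.*

The hypothesis holds for all but countably many $\lambda$, including every rational $\lambda\neq0,\pm1$. For example, the sequence $x_{n+1}=\lfloor x_n/2\rfloor-x_{n-1}$ with $x_0=x_1=k$ is periodic for all but $O(N/\sqrt{\log N})$ of the integers $|k|\le N$.

**Theorem 3.** *Suppose that $\theta/2\pi$ is rational with denominator $q$, and that $\lambda\ne0,\pm1$. Then the periodic points have positive lower density in $\mathbb Z^2$, and $\mathrm{Per}(R)\ge cR^2$ for some $c>0$ and all large $R$. Moreover, with $\varphi$ denoting Euler's function,*
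$$\limsup_{R\to\infty}\frac{\mathrm{Esc}(R)}{R}\le\frac1{\sqrt{3(\varphi(q)-2)}} .$$

Theorem 1 follows at once from Theorems 2 and 3, since $F$ has finite order when $\lambda=0,\pm1$.

The round-off errors along the orbit of a random lattice point define a stationary process (Section 2). Theorem 2 rests on the following fact.

**Theorem 4.** *If $\theta/\pi$ is irrational, the round-off process is weakly mixing: every eigenfunction of its shift is constant.*

For rational and transcendental $\lambda$ the errors are independent, a phenomenon known from [BV, VV, Vl]. The new content of Theorem 4 concerns algebraic irrational $\lambda$. There the errors satisfy a recurrence, which for algebraic integers is deterministic.

**What is not proved.** The full conjecture remains open. Theorem 1 counts orbits rather than points. For irrational $\theta/\pi$, I do not prove that the periodic points have positive density in $\mathbb Z^2$.

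**Method.** Comparing symmetric points with escape routes is the idea of [AP]. We bound the number of escape routes by the mean radial displacement over many steps (Section 4). This displacement is sublinear unless the errors resonate with the rotation, and Theorem 4 excludes resonance.

## 2. The round-off process

Put $\zeta=e^{i\theta}$ and $I=[-\eta,1-\eta)$. For $z\in\mathbb Z^2$ write $F^nz=(x_n,x_{n-1})$, and let $e_n=e_n(z)=\lambda x_n-f(x_n)$. Then
$$\lambda x_n-x_{n+1}-x_{n-1}=e_n\in I. \tag{1}$$
Conversely, every integer sequence for which the left side of (1) always lies in $I$ comes from an orbit.

Suppose that $\lambda$ is algebraic. Let $P(t)=\sum P_jt^j$ be the primitive minimal polynomial of $\zeta$ over $\mathbb Z$. Denote its degree by $m+2$ and its leading coefficient by $a\ge1$. Since $\zeta\neq\pm1$ and $\zeta^{-1}=\bar\zeta$ is also a root, $P$ is palindromic. Write
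$$P(t)=(t^2-\lambda t+1)\,Q(t),\qquad Q(t)=\sum_{j=0}^m c_jt^j\in\mathbb R[t],\qquad c_0=c_m=a .$$
Here $m=2\deg\lambda-2$. When $m\ge2$, index the coordinates of $\mathbb R^m$ by $0,\dots,m-1$ and put
$$Mw=\Big(w_1,\dots,w_{m-1},\,-\frac1a\sum_{j<m}c_jw_j\Big),\qquad b=\Big(0,\dots,0,\frac1a\Big).$$
The eigenvalues of $M$ are the roots of $Q$, and $|\det M|=1$.

For $w,w'\in I^m$ with $w'\in Mw+\mathbb Zb$, call $w'$ a *successor* of $w$, and $w$ a *predecessor* of $w'$. Because $c_0=c_m=a$, each point has exactly $a$ successors and exactly $a$ predecessors. The zeroth coordinates of the predecessors form the intersection of $I$ with a coset of $\frac1a\mathbb Z$.

**Proposition 5.** *There is a stationary process $(\varepsilon_n)_{n\in\mathbb Z}$ with values in $I$ such that*
$$\frac1{R^2}\sum_{z\in\mathbb Z^2\cap R\Omega}\phi\Big(\frac zR,e_0(z),\dots,e_{n-1}(z)\Big)\longrightarrow\int_\Omega\mathbb E\,\phi(p,\varepsilon_0,\dots,\varepsilon_{n-1})\,dp \tag{2}$$
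*for every $n\geq1$, every compact Jordan measurable $\Omega\subset\mathbb R^2$ and every continuous $\phi$ on $\Omega\times\mathbb R^n$. Moreover:*

*(i) If $\lambda$ is rational or transcendental, the $\varepsilon_n$ are independent.*

*(ii) Otherwise $W_n=(\varepsilon_n,\dots,\varepsilon_{n+m-1})$ is uniformly distributed on $I^m$, and $(W_n)$ is the Markov chain that moves to each successor with probability $1/a$.*

*Proof.* Let $y_k=y_k(z)$ solve $y_{k+1}=\lambda y_k-y_{k-1}$ with $y_{-1}=x_{-1}$ and $y_0=x_0$. Each $y_k$ is a linear form in $z$. The differences $\Delta_k=y_k-x_k$ satisfy
$$\Delta_{-1}=\Delta_0=0,\qquad \Delta_{k+1}\equiv y_{k+1}\pmod 1,\qquad e_k=\Delta_{k+1}-\lambda\Delta_k+\Delta_{k-1}\in I. \tag{3}$$
For any point $(y_1,\dots,y_n)$ of $\mathbb T^n=\mathbb R^n/\mathbb Z^n$, the conditions (3) determine $e_0,\dots,e_{n-1}$ recursively. This defines a bijection $\Phi_n:\mathbb T^n\to I^n$. When $y_1,\dots,y_{n-1}$ are fixed, $e_{n-1}$ is a translate of $y_n$ modulo $1$.

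Let $K_n\subset\mathbb T^n$ be the closure of the image of the homomorphism $z\mapsto(y_1,\dots,y_n)$ on $\mathbb Z^2$. Define the law of $(\varepsilon_0,\dots,\varepsilon_{n-1})$ as the image under $\Phi_n$ of the Haar measure of $K_n$. These laws are consistent, since $K_n$ projects onto $K_{n-1}$.

A character $(h_1,\dots,h_n)\in\mathbb Z^n$ annihilates $K_n$ exactly when the form $\sum h_ky_k$ is an integer combination of $y_0$ and $y_{-1}$. The real solutions of the linear recurrence are the sequences $\operatorname{Re}(\alpha\zeta^k)$ with $\alpha\in\mathbb C$. So this happens exactly when
$$\sum_{k=-1}^nh_k\zeta^k=0\quad\text{for some integers }h_0,h_{-1}.$$

If $\lambda$ is transcendental, or if $n\le m$, it follows that $K_n=\mathbb T^n$. Then $\varepsilon_0,\dots,\varepsilon_{n-1}$ are independent and uniform on $I$.

Now let $\lambda$ be algebraic and $n>m$. By Gauss's lemma, the possible values of $h_n$ are exactly the multiples of $a$. So the kernel of $K_n\to K_{n-1}$ is $\frac1a\mathbb Z/\mathbb Z$. Given the earlier terms, $\varepsilon_{n-1}$ is therefore uniform on the intersection of $I$ with a coset of $\frac1a\mathbb Z$. The coset is identified by (3), which gives, for $k\ge0$,
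$$\sum_{j=0}^mc_j\varepsilon_{k+j}=\sum_{j=0}^{m+2}P_j\Delta_{k-1+j}\equiv0\pmod1 .$$
The congruence holds because the second sum is, modulo $1$, a character annihilating the relevant group $K_n$.

For rational $\lambda$ we have $m=0$, so the $\varepsilon_k$ are independent and uniform on $I\cap\frac1a\mathbb Z$. For $m\ge2$ we obtain the chain in (ii). It preserves Lebesgue measure, because $|\det M|=1$ and every point has $a$ predecessors. In all cases the process is stationary, and so it extends to negative times.

By Weyl's criterion, the pairs $(z/R,(y_1,\dots,y_n))$ equidistribute in $\Omega\times K_n$. To deduce (2), it suffices that $\Phi_n|_{K_n}$ be continuous almost everywhere. For rational $\lambda$ this holds because $K_n$ is finite. Otherwise, discontinuities occur only where some $\varepsilon_k=-\eta$, and this has probability zero because $\varepsilon_k$ is uniform on $I$. ∎

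## 3. Proof of Theorem 4

An independent stationary process is weakly mixing. So assume that $\lambda$ is algebraic, that $m\ge2$, and that $\zeta$ is not a root of unity. The eigenvalues of $M$ are conjugates of $\zeta$, so none of them is a root of unity.

For $0\le j\le m$ put
$$L_j=\sum_{0\le i<j}\mathbb Z\,M^ib,\qquad L=L_m .$$
For $0\le i<m$, the first nonzero coordinate of $M^ib$ has index $m-1-i$ and equals $1/a$. This has three consequences:

* $L$ is a lattice, and $I^m+L=\mathbb R^m$.
* $L_{m-1}$ consists of the vectors of $L$ whose zeroth coordinate vanishes.
* If $a=1$, then $I^m$ is a fundamental domain for $L$.

We shall extend eigenfunctions to periodic functions on $\mathbb R^m$ and apply the following lemma.

**Lemma 6.** *Let $g$ be an $L$-periodic, locally square-integrable function on $\mathbb R^m$. If $g\circ M=\omega g$ almost everywhere, with $|\omega|=1$, then $g$ is constant.*

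*Proof.* Write $g(w)=\sum\hat g(\xi)e^{2\pi i\xi\cdot w}$, with $\hat g=0$ off the dual lattice. Comparing the Fourier transforms of the tempered distributions $g\circ M$ and $\omega g$ gives $\hat g(\xi)=\omega\,\hat g(M^{\mathsf T}\xi)$. Since $\hat g$ is square-summable, every $\xi$ in its support has a finite orbit under $M^{\mathsf T}$. No eigenvalue of $M$ is a root of unity, so $\xi=0$. ∎

### 3.1. The case $a\ge2$

Let $g$ be an eigenfunction with eigenvalue $\omega$. Approximate $g$ in $L^2$ by a function of finitely many $\varepsilon_n$, and shift the approximation far in either direction. This shows that $g$ is measurable with respect to $(W_n)_{n\ge0}$, and also with respect to $(W_n)_{n\le0}$. By the Markov property,
$$g=\mathbb E[g\mid (W_n)_{n\le0}]=\mathbb E[g\mid W_0].$$
So we may regard $g$ as an element of $L^2(I^m)$ satisfying
$$g(w')=\omega g(w)\quad\text{for almost every $w$ and every successor $w'$ of $w$.}\tag{4}$$

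Call $l\in\mathbb R^m$ *neutral* if $g(w+l)=g(w)$ for almost every $w$ such that $w,w+l\in I^m$.

**Claim.** *If $l$ is neutral and $l_0\in\{0,1/a\}$, then $Ml+kb$ is neutral for every $k\in\mathbb Z$.*

To prove this, let $w$ and $w'=w+Ml+kb$ lie in $I^m$. Take the predecessor $v$ of $w$ with $v_0\in[-\eta,-\eta+1/a)$. Then $v_0+l_0\in I$, because $a\ge2$. For $j\ge1$ we have $v_j+l_j=w'_{j-1}\in I$. So $v+l$ lies in $I^m$ and is a predecessor of $w'$. The map $w\mapsto v$ is piecewise affine and nonsingular. Hence (4) gives, for almost every such $w$,
$$g(w')=\omega g(v+l)=\omega g(v)=g(w).$$
This proves the claim.

Since $L_{j+1}=ML_j+\mathbb Zb$, induction from $L_0=\{0\}$ shows that all vectors of $L$ are neutral. Apply the claim once more, to the vectors of $M^{m-1}b+L_{m-1}$. It shows that all vectors of $M^mb+L$ are neutral.

Thus $g$ extends to an $L$-periodic function on $\mathbb R^m$, and the extension also has period $M^mb$. As $ML\subset L+\mathbb ZM^mb$, the function $g\circ M$ is $L$-periodic. By (4) it equals $\omega g$ almost everywhere on $I^m$, and hence on $\mathbb R^m$. By Lemma 6, $g$ is constant.

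### 3.2. The case $a=1$

Now the chain is deterministic. Identify $I^m$ with the torus $X=\mathbb R^m/L$, with Haar measure $\mu$. The successor map is an invertible measure-preserving transformation $T$ of $X$. The variable $\varepsilon_n(w)$ is the zeroth coordinate of the representative of $T^nw$ in $I^m$.

The map $T$ is discontinuous. For hyperbolic maps of this kind, ergodicity is proved by the Hopf–Sinai method [Ch, LW]. Our matrix $M$ may also have eigenvalues on the unit circle. We give a direct variant of that method which allows for them.

For $v\in\mathbb R^m$ and $n\in\mathbb Z$, put $v_n=(M^nv)_0$. This identifies $\mathbb R^m$ with the space of two-sided real solutions of $\sum_jc_jv_{n+j}=0$. For $w\in X$ we have
$$\varepsilon_0(w)+v_0\in I\ \Longrightarrow\ T(w+v)=Tw+Mv, \tag{5}$$
$$\varepsilon_{-1}(w)+v_{-1}\in I\ \Longrightarrow\ T^{-1}(w+v)=T^{-1}w+M^{-1}v, \tag{6}$$
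$$\varepsilon_{-1}(w+v)\equiv\varepsilon_{-1}(w)+v_{-1}\pmod1. \tag{7}$$

For (5), take $w\in I^m$. The representative of $w+v$ in $I^m$ is $w+v+l$ with $l\in L_{m-1}$, and $Ml\in L$. Statement (6) is (5) applied to $T^{-1}w$ and $M^{-1}v$. For (7), note that $M^{-1}b=(-1,0,\dots,0)$. Hence the linear form $w\mapsto(M^{-1}w)_0$ is integer-valued on $L$ and is congruent to $\varepsilon_{-1}(w)$ modulo $1$.

By Kronecker's theorem, the monic polynomial $P$ has a root $\beta$ with $|\beta|>1$. Both $\beta$ and $\beta^{-1}$ are roots of $Q$. Let $E\subset\mathbb R^m$ be the $M$-invariant subspace of solutions
$$v_n=\operatorname{Re}(\alpha\beta^{n+1}),\qquad\alpha\in\mathbb C.$$
Let $s$ be the solution $s_n=\operatorname{Re}\beta^{-n-1}$. Vectors of $E$ are contracted by backward iteration of $M$, and $s$ is contracted by forward iteration.

**Step 1: Hopf's argument.** Fix $\omega$ with $|\omega|=1$. Let $g$ be the orthogonal projection of a continuous function $\phi$ on $X$ to the $\omega$-eigenspace. Such projections are dense in the eigenspace, so it suffices to prove that $g$ is constant.

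The averages
$$\frac1N\sum_{n=0}^{N-1}\omega^{-n}\phi\circ T^n\qquad\text{and}\qquad\frac1N\sum_{n=0}^{N-1}\omega^{n}\phi\circ T^{-n}$$
both converge to $g$ in $L^2$, and hence almost everywhere along a subsequence. So there is a $T$-invariant set $X_0$ of full measure on which $g\circ T=\omega g$ and the following holds: if the orbits of $w,w'\in X_0$ are forward asymptotic or backward asymptotic, then $g(w)=g(w')$.

**Step 2: $g$ does not jump across the discontinuity.** For $v\in E$ let
$$J(v)=\{w\in X:\ \varepsilon_{-1}(w)+v_{-1}\notin I,\ \ g(w+v)\ne g(w)\}.$$
Clearly $\mu(J(v))\le|v_{-1}|$. We claim that
$$\mu(J(tv))=o(t)\qquad(t\downarrow0).\tag{8}$$

If $v_{-1}=0$, the set is empty. By (7), $J(-v)=J(v)+v$. So we may assume that $v_{-1}=1$. Choose $A\ge1$ such that the summable sequence $h_n=A|\beta|^{-|n+1|}$ bounds $|v_n|$ for $n\le-2$ and bounds $|s_n|$ for $n\ge0$. Put
$$N_n(\delta)=\{w:\operatorname{dist}(\varepsilon_n(w),\partial I)\le\delta\},\qquad Y_t=N_{-1}(t)\cap\bigcup_{n\ne-1}N_n(th_n).$$
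We have $\mu(N_n(\delta))\le2\delta$.

Fix $n\ne-1$. The cube $I^m$ splits into finitely many polytopes on which $\varepsilon_{-1}$ and $\varepsilon_n$ are affine, with linear parts $u\mapsto u_{-1}$ and $u\mapsto u_n$. These two forms are linearly independent. Indeed, on the complex solutions $(\beta^{k+1})_k$ and $(\beta^{-k-1})_k$, the first takes the values $1,1$, while the second takes the distinct values $\beta^{n+1},\beta^{-n-1}$. Hence $\mu(N_{-1}(t)\cap N_n(th_n))\le C_nt^2$ for some constant $C_n$. By dominated convergence,
$$\mu(Y_t)\le\sum_{n\ne-1}\min(C_nt^2,\,2th_n)=o(t).$$

Let $0<t<1/2$, and suppose that $\varepsilon_{-1}(w)+t\notin I$. After discarding a set of $w$ of measure at most $3\mu(Y_t)$, we may assume that the four points
$$w,\qquad w+tv,\qquad w+ts,\qquad w+ts+tv$$
lie in $X_0$, and that the first three lie outside $Y_t$. Since $v_{-1}=s_{-1}=1$, (7) gives
$$\varepsilon_{-1}(w+tv)=\varepsilon_{-1}(w+ts)\in[-\eta,-\eta+t).$$
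So the first three points lie in $N_{-1}(t)$. They therefore avoid $N_n(th_n)$ for every $n\ne-1$.

Iterating (5), we find that $w$ is forward asymptotic to $w+ts$, and that $w+tv$ is forward asymptotic to $w+tv+ts$. We also have $\varepsilon_{-1}(w+ts)+t\in I$. Iterating (6), we find that $w+ts$ is backward asymptotic to $w+ts+tv$. Thus
$$g(w)=g(w+ts)=g(w+ts+tv)=g(w+tv).$$
This shows that $\mu(J(tv))\le3\mu(Y_t)$, which proves (8).

**Step 3: $g$ is invariant under $E$.** Fix $v\in E$ and let
$$\Theta(t)=\mu\{w:g(w+tv)\ne g(w)\}.$$
Suppose that $w,w+tv\in X_0$ and $g(w+tv)\ne g(w)$. These points are not backward asymptotic. By (6), there is therefore a least $k\ge0$ with $\varepsilon_{-k-1}(w)+tv_{-k-1}\notin I$. For this $k$ we have $T^{-k}(w+tv)=T^{-k}w+tM^{-k}v$. The eigenvalue equation then shows that $T^{-k}w\in J(tM^{-k}v)$. Hence
$$\Theta(t)\le\sum_{k\ge0}\mu\big(J(tM^{-k}v)\big).$$
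The $k$th term is $o(t)$ by (8), and it is at most $t|v_{-k-1}|$. By dominated convergence, $\Theta(t)=o(t)$.

Translation invariance of $\mu$ gives $\Theta(1)\le N\Theta(1/N)$ for every $N$. Letting $N\to\infty$ gives $\Theta(1)=0$.

**Step 4: conclusion.** Lift $g$ to $\mathbb R^m$. Since $ML_{m-1}\subset L$, the function $g\circ M-\omega g$ vanishes almost everywhere on the slab
$$I^m+L_{m-1}=\{w:w_0\in I\}.$$
By Step 3 and the equality $ME=E$, this function is invariant under translation by each vector of $E$. Choose $v\in E$ with $v_0=1$. The translates of the slab by $\mathbb Zv$ cover $\mathbb R^m$. So $g\circ M=\omega g$ almost everywhere, and $g$ is constant by Lemma 6. This proves Theorem 4. ∎

## 4. Few orbits cross an annulus

In this section $\theta$ is arbitrary. Put $Z(x,y)=x-\bar\zeta y$, so that $|Z(z)|=\|z\|\sin\theta$. By (1), $Z(Fz)=\zeta Z(z)-e_0(z)$. Hence
$$Z(F^nz)=\zeta^n\big(Z(z)-D_n(z)\big),\qquad D_n(z)=\sum_{k=0}^{n-1}\zeta^{-k-1}e_k(z).\tag{9}$$
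In particular, one step changes the norm by at most $C=1/\sin\theta$. Define
$$\mathcal D_n=\sum_{k=0}^{n-1}\zeta^{-k-1}\varepsilon_k,\qquad \gamma=\inf_{n\ge1}\frac{\mathbb E|\mathcal D_n|}{n}.$$

Let $R<R'$. A *crossing* is a sequence of distinct points $z,Fz,\dots,F^kz$ with $\|z\|\le R$ and $\|F^kz\|>R'$. Let $\mathcal C(R,R')$ be the largest number of pairwise disjoint crossings.

An orbit that meets $B_R$ and is not contained in $B_{R'}$ contains a crossing, whether it is periodic or escaping. So there are at most $\mathcal C(R,R')$ such orbits. In particular,
$$\mathrm{Esc}(R)\le\mathcal C(R,R').\tag{10}$$

**Lemma 7.** *For every $\sigma>1$,*
$$\limsup_{R\to\infty}\frac{\mathcal C(R,\sigma R)}{R}\le(1+\sigma)\gamma .$$

*Proof.* Fix $n\ge1$ and put
$$\rho(z)=\min\big(\max(\|z\|,R),\,\sigma R\big),\qquad \psi=\frac1n\sum_{j=0}^{n-1}\rho\circ F^j .$$
Then $|\psi-\rho|\le Cn$, and $\psi\circ F-\psi=(\rho\circ F^n-\rho)/n$.

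Along each crossing, $\psi$ increases by at least $(\sigma-1)R-2Cn$. For disjoint crossings, the total increase is at most $\sum_{z\in\mathbb Z^2}(\psi(Fz)-\psi(z))_+$. Therefore
$$\big((\sigma-1)R-2Cn\big)\,\mathcal C(R,\sigma R)\le\frac1n\sum_{R-Cn\le\|z\|\le\sigma R}\big(\|F^nz\|-\|z\|\big)_+ .\tag{11}$$

Let $R\to\infty$ with $n$ fixed. The points with $\|z\|<R$ contribute $O_n(R)$ to the sum. For the other points, (9) gives
$$\|F^nz\|-\|z\|=-\frac1{\sin\theta}\operatorname{Re}\Big(D_n(z)\frac{\overline{Z(z)}}{|Z(z)|}\Big)+O_n(1/R).$$
Apply (2) with $\Omega=\{p:1\le\|p\|\le\sigma\}$. This region has area $\pi(\sigma^2-1)\sin\theta$, and $\arg Z$ is uniformly distributed on it. For $D\in\mathbb C$, the mean of $(\operatorname{Re}De^{it})_+$ over $t\in[0,2\pi]$ is $|D|/\pi$. So the sum in (11) equals
$$(\sigma^2-1)R^2\,\mathbb E|\mathcal D_n|+o(R^2).$$
Divide (11) by $(\sigma-1)R^2$, let $R\to\infty$, and take the infimum over $n$. ∎

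**Corollary 8.** *Let $\theta/\pi$ be irrational and $\sigma>1$. Then $\mathcal C(R,\sigma R)=o(R)$. If $\lambda$ is also rational, then $\mathcal C(R,\sigma R)=O_\sigma(R/\sqrt{\log R})$.*

*Proof.* By von Neumann's ergodic theorem, $\mathcal D_n/n$ converges in $L^2$ to an element of the $\zeta$-eigenspace of the shift. Since $\zeta\ne1$, this eigenspace is zero by Theorem 4. Thus $\gamma=0$, and Lemma 7 applies.

If $\lambda$ is rational, its denominator is $a\ge2$. The vector $(y_1,\dots,y_n)$ modulo $1$ depends only on $z$ modulo $a^n$. So on any lattice square of side $a^n$, the vector $(e_0,\dots,e_{n-1})$ has exactly the law of $(\varepsilon_0,\dots,\varepsilon_{n-1})$. These variables are independent and identically distributed, and $\sum_{k<n}\zeta^{-k}$ is bounded. Hence $\mathbb E|\mathcal D_n|=O(\sqrt n)$.

Take $n=\lfloor\log_aR\rfloor$ and cover $B_{\sigma R}$ by $O_\sigma(R^2/a^{2n})$ such squares. By (9), each term of the sum in (11) is at most $C|D_n(z)|$. So the sum is $O_\sigma(R^2\sqrt n)$, and $\mathcal C(R,\sigma R)=O_\sigma(R/\sqrt n)$. ∎

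## 5. Proof of Theorem 2

We recall the standard structure of symmetric orbits [DeV, AP]. Call $c\in\frac12\mathbb Z$ a *centre* of the sequence $(x_n)$ if $x_{2c-n}=x_n$ for all $n$. The recurrence $x_{n+1}+x_{n-1}=f(x_n)$ is invariant under time reversal. Hence:

* $n-\frac12$ is a centre exactly when $x_n=x_{n-1}$;
* $n-1$ is a centre exactly when $2x_n=f(x_{n-1})$.

So the symmetric points of the orbit occur at the times $\lfloor c\rfloor+1$, where $c$ runs over the centres.

Two distinct centres $c,c'$ give the period $2|c-c'|$. If the least period is $N$ and $c$ is a centre, then the set of centres is $c+\frac N2\mathbb Z$. It follows that an escaping orbit contains at most one symmetric point, and that a symmetric orbit of least period $N\ge2$ contains exactly two. There are only finitely many fixed points, since they satisfy $x=y$ and $f(x)=2x$.

**(a)** This follows from (10) and Corollary 8.

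**(b)** Choose $\sigma>1$ with $\sigma^2\le1+\tau$. Suppose that $R/\sigma<\|z\|\le R$ and that the orbit of $z$ violates the stated inequalities. Then the orbit either leaves $B_{\sigma R}$ or meets $B_{R/\sigma^2}$. The number of such orbits is at most
$$\mathcal C(R,\sigma R)+\mathcal C(R/\sigma^2,R/\sigma)=o(R),$$
and each contains at most two symmetric points. Summing over the radii $R\sigma^{-j}$ leaves $o(R)$ exceptional symmetric points in $B_R$. The orbits of the others are bounded, hence periodic.

**(c)** Let $S(R)$ be the number in question. Counting the symmetric points of $B_R$ gives
$$2S(R)+\mathrm{Esc}(R)\ge\kappa R+o(R).$$
Together with (a), this is the lower bound.

For the upper bound, fix $\sigma>1$. All but $o(R)$ of the orbits counted by $S(R)$ lie in $B_{\sigma R}$ and contain exactly two symmetric points. So $2S(R)\le\kappa\sigma R+o(R)$. Now let $\sigma\downarrow1$. ∎

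## 6. Proof of Theorem 3

Here $P$ is the $q$th cyclotomic polynomial, $m=\varphi(q)-2\ge2$, and $\lambda$ is irrational.

**Escaping orbits.** By Proposition 5, any $m$ consecutive terms of $(\varepsilon_n)$ are independent with variance $1/12$. Subtracting the mean from each $\varepsilon_j$ changes $\mathcal D_{km}$ by $O(1)$. After this, each block of $m$ terms has $L^2$ norm $\sqrt{m/12}$. Hence $\mathbb E|\mathcal D_{km}|\le k\sqrt{m/12}+O(1)$, and so
$$2\gamma\le\frac1{\sqrt{3m}}.\tag{12}$$
The bound on $\mathrm{Esc}(R)$ follows from (10) and Lemma 7 on letting $\sigma\downarrow1$.

**Periodic orbits.** Call a periodic orbit *interior* if all its errors $e_n$ lie in the interior of $I$. We first show that one interior orbit gives the remaining assertions. This is the principle behind the toral embedding of Lowenstein and Vivaldi [LV].

Let $(x_n^*)$ be an interior orbit of period $N$. Choose $\delta\in(0,1/2)$ so that all its errors are at distance more than $4\delta$ from $\partial I$. The linear forms $y_n(z)$ of Section 2 have period $q$ in $n$. Consider the points $z\in\mathbb Z^2$ for which every $y_n(z)$ is at distance less than $\delta$ from an integer $t_n$. They form the preimage of a neighbourhood of $0$ in $K_q$, so they have positive lower density.

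For each such $z$, the sequence $(t_n)$ has period $q$ and satisfies $|\lambda t_n-t_{n+1}-t_{n-1}|<4\delta$. By (1), $(x_n^*+t_n)$ is an orbit. Its initial point is $(x_0^*,x_{-1}^*)+z$, and its period divides $qN$. So the points of period at most $qN$ have positive lower density, and $\mathrm{Per}(R)\ge cR^2$.

It remains to prove the following.

**Lemma 9.** *There is an interior periodic orbit.*

*Proof.* If $\eta>0$, the origin is one. So let $\eta=0$. Since $\lambda$ is irrational, a periodic orbit is interior exactly when no $x_n$ is zero. Suppose, for a contradiction, that every periodic orbit has a zero term.

Fix $\sigma>1$. From each nonzero symmetric point of $B_R$, follow the orbit forward until it first lies on the line $x=0$ or outside $B_{\sigma R}$. We claim that the resulting segments are finite and pairwise disjoint.

This is clear for escaping orbits, which contain at most one symmetric point. Consider a nonzero periodic sequence with consecutive centres $c$, $c+N/2$ and $c+N$. It cannot vanish at an integer centre $c'$: otherwise $2x_{c'+1}=f(0)=0$, and the whole sequence would vanish. By symmetry and periodicity, it therefore has a zero in each of the open intervals $(c,c+N/2)$ and $(c+N/2,c+N)$. Its two symmetric points occur at the first integer times in these intervals. The segments starting from them stay within the respective intervals, so they are disjoint. This proves the claim.

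Each segment either is a crossing or ends at one of the $2\sigma R\sin\theta+O(1)$ points of $B_{\sigma R}$ on the line $x=0$. Thus
$$\kappa R\le2\sigma R\sin\theta+\mathcal C(R,\sigma R)+o(R).$$
Let $R\to\infty$ and then $\sigma\downarrow1$. Lemma 7 and (12) give
$$\chi(\theta):=2\cos(\theta/2)+1-2\sin\theta\le\frac1{\sqrt{3m}}.\tag{13}$$

With $r=\sin(\theta/2)$ we have $\chi'(\theta)=4r^2-r-2$. So $\chi$ first decreases and then increases on $(0,\pi)$. Its minimum is $0.2619\ldots$, attained at $r=(1+\sqrt{33})/8$. The corresponding angle lies between $4\pi/7$ and $5\pi/7$. Since $m$ is even, there are three cases.

* If $m\ge6$, the right side of (13) is less than $0.24$. This is a contradiction.
* If $m=4$, then $\theta=k\pi/7$, or $\theta=k\pi/9$ with $3\nmid k$. None of these angles lies strictly between $4\pi/7$ and $5\pi/7$. We have $\chi(4\pi/7)>0.297$ and $\chi(5\pi/7)>0.304$, whereas $1/\sqrt{12}<0.289$. This contradicts (13).
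* If $m=2$, then $q\in\{5,8,10,12\}$. We have $\chi(2\pi/5)>0.71$ and $\chi(4\pi/5)>0.44$, whereas $1/\sqrt6<0.41$. So (13) leaves only $\theta=3\pi/5$ and $\theta=3\pi/4$.

The two remaining angles correspond to $\lambda=(1-\sqrt5)/2$ and $\lambda=-\sqrt2$. For these values, respectively, the following strings satisfy $x_{n+1}+x_{n-1}=\lfloor\lambda x_n\rfloor$:
$$1,\,-4,\,1,\,3,\,-3,\,-2,\,4,\,-1,\,-4,\,3,\,2,\,-5,\,1,\,4,\,-4,\,-2,\,5,\,-2;$$
$$1,\,1,\,-3,\,3,\,-2,\,-1,\,3,\,-4,\,2,\,1,\,-4,\,4,\,-2,\,-2 .$$
Each string has a centre at both ends. So each extends by reflection to a periodic sequence with no zero term, which is the final contradiction. ∎

This completes the proof of Theorem 3, and hence of Theorem 1.
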